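\documentclass{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\shD}{\mathcal{D}}
\newcommand{\shN}{\mathcal{N}}
\newcommand{\fok}{\mathfrak{k}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Un}{\operatorname{U}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Spq}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
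\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\ra}{\rightarrow}
\newcommand{\quadand}{\quad\text{and}\quad}

\begin{document}

\title[Holonomy Groups of Complete Manifolds]
      {Holonomy Groups of Complete Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berger's list describes the identity components of irreducible nonsymmetric holonomy groups.
We show that in dimension at least five, every compact group of orthogonal matrices
whose identity component is on this list is the holonomy group of a complete Riemannian manifold.
The proof uses free group actions on moduli spaces of Nahm data,
on Calabi--Yau conic bundles, and on a $G_2$-manifold of cohomogeneity one.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In this paper we study holonomy groups of Riemannian manifolds that are not simply connected.
The \emph{holonomy group} $H\subset\Or(n)$ of a connected Riemannian $n$-manifold consists of the
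parallel transports along loops at a base point, and its identity component $H^0$ comes from the contractible loops.
Suppose that the manifold is locally irreducible and not locally symmetric.
By Berger's theorem (\cite{Berger}, see also \cite{Besse}, Chapter 10), $H^0$ is then one of
$$
\SO(n),\quad \Un(m),\quad \SU(m),\quad \Spq(m)\cdot\Spq(1),\quad \Spq(m),\quad G_2,\quad \Spin(7)
$$
in its standard representation. We call these the \emph{Berger groups}.
Each of them occurs for a complete metric, the last two cases being due to Bryant and Salamon \cite{Bryant; Salamon}.

This leaves the problem of which groups of components $\Gamma=H/H^0$ occur. The main cases are
$H^0=\SU(m)$, where $\Gamma$ is a subgroup of $\Or(2)$, and $H^0=\Spq(m)$, where it is a subgroup of $\SO(3)$.
The problem was taken up by McInnes \cite{McInnes} for compact Ricci-flat manifolds, and by Wang \cite{Wang}, who listed
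the groups compatible with a parallel spinor. Moroianu and Semmelmann \cite{Moroianu; Semmelmann} realized groups from Wang's list
by means of Riemannian cones, which are incomplete.

On compact manifolds the holomorphic Lefschetz formula imposes severe restrictions:
for $\SU(m)$ the group $\Gamma$ has at most four elements, and for $\Spq(m)$ the order of each element divides $m+1$.
So only finitely many groups are possible in each dimension.
Compact examples include Hitchin's quotient of a K3 surface by the four-group \cite{Hitchin}, and
the Enriques manifolds of \cite{Oguiso; Schroeer} and \cite{Boissiere et al}, where $\Gamma$ is cyclic of order $2$, $3$ or $4$.
Without compactness there is more room. Indeed, \c{S}uvaina \cite{Suvaina} and Wright \cite{Wright} found that
all finite cyclic groups occur for quotients of four-dimensional ALE spaces.

The goal of this paper is to solve the problem for complete manifolds and compact groups in all dimensions $n\geq 5$.
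Our main result is that completeness imposes no restriction at all:
\emph{Every compact subgroup of $\Or(n)$, $n\geq 5$, whose identity component is a Berger group
is the holonomy group of a complete Riemannian $n$-manifold} (Theorem \ref{main}).
In particular, all cyclic and dihedral groups $\Gamma$ occur with $\SU(m)$ for each $m\geq 3$.
These, together with the tetrahedral, octahedral and icosahedral groups, occur with $\Spq(m)$ for each $m\geq 2$.
Moreover, there is a complete nonorientable manifold with holonomy group $G_2\times\{\pm1\}$.
We do not settle dimension four, nor the case of holonomy groups that are not closed.

To prove this, one has to find \emph{free} actions of finite groups with prescribed representation on the parallel forms.
In each case, freeness will be read off from an equivariant map to a simpler space.
For $\Spq(m)$ we use the moduli spaces of solutions to \emph{Nahm's equations} introduced by Kronheimer \cite{Kronheimer} and Dancer \cite{Dancer}.
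They lead to complete hyperk\"ahler manifolds on which the whole group $\SU(2)$ acts freely and rotates the complex structures,
as it does on the cones used in \cite{Moroianu; Semmelmann}.

For $\SU(m)$ we have to construct the metrics. They live on crepant resolutions of quotients of the affine hypersurfaces
$$
xy+z_1^\ell+\ldots+z_{m-1}^\ell=1
$$
by an involution. The rotations act in the same way as in the four-dimensional examples of \c{S}uvaina and Wright.
The resolution serves to remove the fixed points of the antiholomorphic symmetries.
We start from a cone metric of Liu, Sano and Tasin \cite{Liu; Sano; Tasin} and glue in Eguchi--Hanson metrics
along a noncompact submanifold, in the manner of Joyce (\cite{Joyce}, Chapter 9) and Conlon, Degeratu and Rochon \cite{Conlon; Degeratu; Rochon}.
The Monge--Amp\`ere equation is then solved by the method of Tian and Yau \cite{Tian; Yau}.
For $G_2$ we exhibit a free involution on a manifold of Foscolo, Haskins and Nordstr\"om \cite{Foscolo; Haskins; Nordstroem}.

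\section{Holonomy groups and free actions}
\label{Holonomy}

Throughout, we assume $n\geq 5$. Let $H^0\subset\Or(n)$ be a Berger group, and $N$ be its normalizer.
Recall that the compact subgroups $H\subset\Or(n)$ with identity component $H^0$ correspond to the finite subgroups $\Gamma\subset N/H^0$.
The normalizers are well-known, and follow from Schur's Lemma and the outer automorphism groups.
For $\Un(m)$ and $\SU(m)$, the normalizer is generated by $\Un(m)$ and complex conjugation.
For $\Spq(m)$ it is $\Spq(m)\cdot\Spq(1)$, and for $G_2$ it is $G_2\times\{\pm1\}$.
The groups $\Spq(m)\cdot\Spq(1)$ and $\Spin(7)$ are their own normalizers.
Whenever $N/H^0$ is nontrivial, it acts faithfully on a real vector space $E$ of $H^0$-invariant forms, as follows:
$$
\begin{array}{lll}
H^0 & \text{basis of $E$} & N/H^0\\
\hline
\SO(n) & \text{the volume form} & \{\pm1\}\\
\Un(m) & \text{the K\"ahler form} & \{\pm1\}\\
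\SU(m) & \text{$\Real\Omega,\Imag\Omega$ for the complex volume form $\Omega$}\quad & \Or(2)\\
\Spq(m)\quad & \text{the three K\"ahler forms} & \SO(3)\\
G_2 & \text{the 3-form $\varphi$} & \{\pm1\}
\end{array}
$$
On a manifold with holonomy group $H^0$, we regard $E$ as a space of parallel forms.

\begin{lemma}
\label{quotient}
Let $X$ be a connected Riemannian manifold whose holonomy group $H^0$ appears in the table, and let $G$ be a finite group
acting freely by isometries. Then the holonomy group of $X/G$ has identity component $H^0$, and its group of components
is the image of the representation of $G$ on $E$.
\end{lemma}

\proof
Fix $x\in X$. A loop in $X/G$ lifts to a path from $x$ to $gx$ for some $g\in G$, and every $g$ arises in this way.
The holonomy of the loop is parallel transport along the path, followed by $dg^{-1}$.
For fixed $g$ these maps form a coset of $H^0$, which acts on parallel forms as $g^*$.
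\qed

\medskip
Let us first dispose of the two easy cases.

\begin{proposition}
\label{easy}
The groups $\SO(n)$, $\Un(m)$ and their normalizers are holonomy groups of compact manifolds.
\end{proposition}

\proof
Take a compact $n$-manifold with a metric that is round on some open subset. Its holonomy group is $\SO(n)$ if the manifold is orientable,
and $\Or(n)$ otherwise.

Next, consider the flat torus $\CC^m/\ZZ[i]^m$ with the free antiholomorphic involution $\sigma(z)=\bar z+(1/2,0,\ldots,0)$.
Let $\psi$ be a function with small support that equals $|z|^4$ near the origin, and add a small multiple of $\ddb(\psi+\sigma^*\psi)$
to the K\"ahler form. The curvature tensor at the origin is then a nonzero multiple of that of $\PP^m$,
so the holonomy group is $\Un(m)$. The involution is an isometry and changes the sign of the K\"ahler form, and Lemma \ref{quotient} applies.
\qed

\section{Nahm's equations and hyperk\"ahler quotients}
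\label{Nahm}

Let $K=\SU(2)=\Spq(1)$, and choose a basis $e_1,e_2,e_3$ of its Lie algebra $\fok$ with $[e_b,e_c]=e_a$ for
all cyclic permutations $(a,b,c)$ of $(1,2,3)$. Recall that \emph{Nahm's equations} for $\fok$-valued functions $T_0,\ldots,T_3$ of a real variable $t$ are
$$
\dot T_a+[T_0,T_a]=[T_b,T_c].
$$
A \emph{gauge transformation} $u:[0,1]\ra K$ acts by $T_0\mapsto uT_0u^{-1}-\dot uu^{-1}$ and $T_a\mapsto uT_au^{-1}$.
Let $\shN$ be the space of solutions on $[0,1]$, modulo the gauge transformations with $u(0)=u(1)=1$.
Let $\shD$ be the analogous space of solutions on $(0,1]$ for which $T_0$ and the $T_a+e_a/t$ are regular at $t=0$.
Both spaces carry the $L^2$-metric, together with three complex structures coming from the identification of quadruples
with functions into $\fok\otimes\HH$. We shall use the following results of Kronheimer \cite{Kronheimer}, Dancer \cite{Dancer},
Dancer and Swann \cite{Dancer; Swann}, and Bielawski \cite{Bielawski}:

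\begin{proposition}
\label{nahm spaces}
The spaces $\shN$ and $\shD$ are complete hyperk\"ahler manifolds of real dimension $12$ and $8$, respectively.
The tangent space of $\shN$ at $T=0$ is the space $\fok\otimes\HH$ of constant quadruples,
and $\shD$ is diffeomorphic to $\SL_2(\CC)\times\CC$.
\end{proposition}

Gauge transformations with arbitrary boundary values give a triholomorphic isometric action of $K\times K$ on $\shN$.
We speak of the actions \emph{at $t=0$} and \emph{at $t=1$}. They commute with the \emph{rotation} by $\gamma\in K$, which keeps $T_0$ and
applies $\Ad(\gamma)$ to the first factor of $\sum e_a\otimes T_a$. This is an isometry, and acts on the three K\"ahler forms via
$\Ad:K\ra\SO(3)$. On the flat hyperk\"ahler manifold $\HH^k$, we likewise have a triholomorphic action of $K$ by left multiplication,
and rotations given by right multiplication. We label the K\"ahler forms so that the rotations again act via $\Ad$.

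Now set $X_2=\shD$. For $m\geq 3$, let $K$ act on
$$
\shN\times\shN\times\HH^{m-3}
$$
at $t=1$ on the first factor, at $t=0$ on the second factor, and by left multiplication on the third.
Since $K$ is semisimple, there is a unique equivariant hyperk\"ahler moment map $\mu$. By uniqueness, it is also equivariant
for simultaneous rotations of the three factors, so it vanishes at the origin.

The action is free. To see this, define $h:\shN\ra K$ by $h(T)=u(0)$, where $u$ is the unique gauge transformation with $u(1)=1$ that
transforms $T_0$ into zero. A gauge transformation with values $\gamma$ at $t=0$ and $\delta$ at $t=1$ has the effect
\begin{equation}
\label{transport}
h\longmapsto \delta h\gamma^{-1},
\end{equation}
whereas rotations do not change $h$. Thus $\mu^{-1}(0)/K$ is a hyperk\"ahler manifold \cite{Hitchin et al}.
It has real dimension $4m$, and is complete because $\mu^{-1}(0)$ is closed and $K$ is compact.
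Let $o$ be the image of the origin, and $X_m$ be the connected component containing $o$.
The actions at the two remaining endpoints induce an \emph{outer action} of $K\times K$ on $X_m$, and the rotations descend as well.

\begin{proposition}
\label{free rotation}
For each $m\geq 2$, there is a free isometric action of $K$ on $X_m$ whose representation on the three K\"ahler forms is $\Ad$.
\end{proposition}

\proof
Suppose first $m\geq 3$. Let $\gamma\in K$ act by its rotation, followed by its action at $t=0$ on the first factor.
By (\ref{transport}), the function $(T,T',v)\mapsto h(T')h(T)$ descends to a map $X_m\ra K$,
and our action multiplies it from the right by $\gamma^{-1}$. So the action is free.

On $\shD$, let $\gamma$ again act by the rotation, followed by a gauge transformation with $u(0)=\gamma$ and $u(1)=1$.
This is well-defined, because the composition preserves the residue $-\sum e_a\otimes e_a$.
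Since $T_0$ is regular, the map $h:\shD\ra K$ is still defined, and it is multiplied by $\gamma^{-1}$.
\qed

\begin{proposition}
\label{holonomy sp}
The holonomy group of $X_m$ is $\Spq(m)$.
\end{proposition}

\proof
The holonomy group is contained in $\Spq(m)$, and Ricci-flat symmetric spaces are flat.
In light of Berger's theorem, it suffices to show that the universal covering is irreducible.

Suppose that $\shD$ is reducible. Then it is a product of two complete simply connected Ricci-flat 4-manifolds.
Since $\shD$ is homotopy equivalent to $S^3$, one of the factors $Z$ is noncompact with $H^1_c(Z,\QQ)\simeq H_3(Z,\QQ)\neq0$.
So $Z$ has at least two ends. By the Splitting Theorem \cite{Cheeger; Gromoll}, it is the product of a line with a
compact simply connected Ricci-flat 3-manifold. The latter would be flat, contradiction.

Now let $m\geq 3$. The quaternionic span of the tangent space to the $K$-orbit of the origin consists of the vectors $(-a,a,0)$, whence
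$$
T_oX_m=\{(a,a,v)\}=(\fok\otimes\HH)\oplus\HH^{m-3}.
$$
The rotations fix $o$, and their space of fixed vectors is $\fok\otimes 1$.
The diagonal subgroup $\Delta\subset K\times K$ of the outer action also fixes $o$. It acts by the adjoint representation
on $\fok$ and by left multiplication on $\HH^{m-3}$. So it has no nonzero fixed vector, and acts irreducibly on $\fok\otimes 1$.

For $a\in\fok$, let $\xi_a$ be the Killing field of $(a,-a)$ under the outer action. It is invariant under rotations, so
$\xi_a(o)\in\fok\otimes1$. The brackets $[\xi_a,\xi_b]$ span the Killing fields of $\Delta$.
Set $T^\vee(t)=-T(1-t)$. The map $(T,T',v)\mapsto(T'^\vee,T^\vee,-v)$ is triholomorphic and $K$-equivariant,
and therefore induces an isometry of $X_m$. This isometry fixes $o$, has differential $-1$ there, and sends $\xi_a$ to $-\xi_a$.
It follows that $\nabla\xi_a$ vanishes at $o$.

Consider the de Rham decomposition of the universal covering into the flat factor and the irreducible nonflat factors.
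Killing fields split accordingly. In particular, the rotations and $\Delta$ preserve each summand in the induced decomposition of $T_oX_m$,
so $\fok\otimes 1$ lies in a single summand. The component of $\xi_a$ on any other factor vanishes to first order at $o$, hence vanishes identically.
Then $\Delta$ acts trivially on the corresponding summand, which must therefore be zero.
Thus there is only one factor.It is not flat, because otherwise the $\xi_a$ would be parallel and commute.
\qed

\begin{theorem}
\label{case sp}
For each $m\geq 2$ and each finite subgroup $\Gamma\subset\SO(3)$, there is a complete Riemannian $4m$-manifold whose holonomy group is
$\Spq(m)\cdot\tilde\Gamma$, where $\tilde\Gamma\subset\Spq(1)$ is the preimage of $\Gamma$.
\end{theorem}

\proof
Apply Lemma \ref{quotient} to $X_m/\tilde\Gamma$, with the action of Proposition \ref{free rotation}.
\qed

\section{Dihedral actions on conic bundles}
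\label{Dihedral}

We now turn to $\SU(m)$, which will occupy us for three sections. Fix integers $m\geq 3$ and $d\geq 1$, and set $e=d(m-2)$ and $\ell=4e$.
Consider the polynomial
$$
P=xy+z_1^\ell+\ldots+z_{m-1}^\ell
$$
and the smooth hypersurface $Y=\{P=1\}\subset\CC^{m+1}$. Recall that $Y$ is homotopy equivalent to a bouquet of $m$-spheres \cite{Milnor}.
It carries a nowhere vanishing holomorphic $m$-form, the Poincar\'e residue, which on the open set $x\neq0$ is given by
$$
\Omega=\frac{dx}{x}\wedge dz_1\wedge\ldots\wedge dz_{m-1}.
$$
It is convenient to split the coordinates into $z'=(z_1,z_2)$ and $w=(x,y,z_3,\ldots,z_{m-1})$.
The involution $\iota(w,z')=(w,-z')$ preserves $Y$ and $\Omega$, and its fixed locus $S\subset Y$ has codimension two.
Let $B\ra\CC^2/\{\pm1\}$ be the minimal resolution, and define
$$
X=\{P=1\}\subset\CC^{m-1}\times B.
$$
Then $\pi:X\ra Y/\iota$ is a crepant resolution, and $\Omega$ induces a nowhere vanishing form on $X$, denoted by the same symbol.
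Note that $(z_1:z_2)$ defines a holomorphic map $X\ra\PP^1$.

Choose a primitive $2e$-th root of unity $\eta$, write $\zeta=\eta^2$, and set
\begin{align*}
g(x,y,z)&=(\zeta x,\zeta^{-1}y,\eta z_1,\eta z_2,\zeta z_3,\ldots,\zeta z_{m-1}),\\
c(x,y,z)&=(\bar x,\bar y,-\bar z_2,\bar z_1,\bar z_3,\ldots,\bar z_{m-1}).
\end{align*}
These maps preserve $Y$ and satisfy $g^e=c^2=\iota$ and $cgc^{-1}=g^{-1}$. Let $\tilde G$ be the group that they generate.
The dihedral group $G=\tilde G/\langle\iota\rangle$ of order $2e$ acts on $X$.

\begin{proposition}
\label{free dihedral}
The action of $G$ on $X$ is free. On the plane spanned by $\Real\Omega$ and $\Imag\Omega$,
the element $g$ acts as a rotation of order $d$, and $c$ acts as a reflection.
\end{proposition}

\proof
For $0<j<e$, neither $g^j$ nor $\iota g^j$ has the eigenvalue $1$. Since $Y$ does not contain the origin, $g^j$ has no fixed point on $Y/\iota$,
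and so has none on $X$. Each $cg^j$ covers the antipodal map $(z_1:z_2)\mapsto(-\bar z_2:\bar z_1)$ of $\PP^1$, whence has no fixed point either.
Finally, we have $g^*\Omega=\zeta^{m-2}\Omega$ and $c^*\Omega=\overline\Omega$.
\qed

\medskip
It turns out that the holonomy can be determined without any knowledge of the metric:

\begin{proposition}
\label{holonomy su}
Each complete K\"ahler metric $\omega$ on $X$ for which $\omega^m$ is a constant multiple of $\Omega\wedge\overline\Omega$ has holonomy group $\SU(m)$.
\end{proposition}

\proof
The form $\Omega$ is parallel, so the holonomy group is contained in $\SU(m)$. Suppose that the inclusion is strict.
By the theorems of de Rham and Berger, the universal covering $\tilde X$ is a product of two Ricci-flat K\"ahler manifolds, or is hyperk\"ahler.
In both cases we have $\Omega=\alpha\wedge\beta$ on $\tilde X$, for certain parallel holomorphic forms of positive degree.

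Since $Y\smallsetminus S$ is simply connected, the map $Y\smallsetminus S\ra X$ lifts to $\tilde X$. By Hartogs' Theorem,
the pullbacks of $\alpha$ and $\beta$ extend to closed holomorphic forms on $Y$. We have $H^j(Y,\CC)=0$ for $0<j<m$.
So $\alpha$ is exact on $Y$, and the same then holds for $\Omega$.
On the other hand, the points of $Y$ with $y=\bar x$ and real $z_j$ form a sphere
$|x|^2+\sum z_j^\ell=1$. The integral of $\Omega$ over this sphere is $\pm2\pi i$ times the volume of
$\{\sum z_j^\ell\leq 1\}\subset\RR^{m-1}$, contradiction.
\qed

\section{Cone metrics and Eguchi--Hanson metrics}
\label{Cone}

Our next task is to construct a $G$-invariant K\"ahler metric on $X$ that is almost Ricci-flat at infinity.
Consider the cone $C=\{P=0\}$, which has an isolated singularity at the origin, and the dilations
$$
\delta_t(x,y,z)=(t^{\lambda\ell/2}x,\ t^{\lambda\ell/2}y,\ t^\lambda z),\qquad \lambda=m/(m-1),\quad t>0.
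$$
With respect to these, $\Omega$ has degree $m$ and $P$ has degree $\kappa=\lambda\ell>4$.

\begin{lemma}
\label{cone metric}
There is a $\tilde G$-invariant smooth function $r>0$ of degree one on $C\smallsetminus\{0\}$ so that $\ddb r^2$ is a K\"ahler form
whose $m$-th power is a constant multiple of $\Omega\wedge\overline\Omega$.
\end{lemma}

\proof
According to Liu, Sano and Tasin \cite{Liu; Sano; Tasin}, a Brieskorn--Pham singularity with exponents $2\leq a_0\leq\ldots\leq a_m$ admits a
Ricci-flat K\"ahler cone metric for its natural grading if and only if
$$
1<\sum 1/a_j<1+m/a_m.
$$
Our exponents $2,2,\ell,\ldots,\ell$ satisfy this condition. For $m=3$, this case is due to Collins and Sz\'ekelyhidi \cite{Collins; Szekelyhidi}.
Let $r$ be the radius function. The logarithm of the ratio between the volume form and $\Omega\wedge\overline\Omega$ is pluriharmonic,
and changes by an additive constant under dilations. Since $C$ is normal and $C\smallsetminus\{0\}$ is simply connected, it extends
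continuously to the origin, hence is constant. Comparing degrees, we see that $r$ has degree one.

It remains to achieve invariance. A graded automorphism of $C$ multiplies $P$ by a scalar. Looking at the terms linear in $x,y$, one sees that it acts
linearly on $(x,y)$ and on $z$ separately. As $\ell\geq4$, the identity component $T$ of the group of graded automorphisms is a two-dimensional torus.
This group acts transitively on the potentials $r^2$ of Ricci-flat K\"ahler cone metrics for the given grading, and the stabilizer
is its maximal compact subgroup $T_c$ (\cite{Nitta; Sekiya} and \cite{Donaldson; Sun}, Appendix).
So these potentials form an affine space under $T/T_c\simeq\RR^2$. The finite group $\tilde G$ normalizes $T$, whence acts by affine maps,
and therefore has a fixed point.
\qed

\medskip
We rescale $\Omega$ by a positive number so that $(\ddb r^2)^m$ equals $dV=i^{m^2}\Omega\wedge\overline\Omega$.
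Extend $r^2$ to a $\tilde G$-invariant smooth positive function $\Psi$ of degree two on $\CC^{m+1}\smallsetminus\{0\}$, and write $r=\Psi^{1/2}$.
The dilation $\delta_t^{-1}$ moves $Y$ to the level set $P=t^{-\kappa}$, and on the region $1/2\leq r\leq 2$ the level sets near $C$ form a smooth family.
It follows that $\omega_1=\ddb\Psi$ is an asymptotically conical K\"ahler metric on $Y$ outside a compact set, with
\begin{equation}
\label{error cone}
\omega_1^m=(1+O(r^{-\kappa}))\,dV
\end{equation}
and the corresponding estimates for all derivatives (compare \cite{Conlon; Hein}, Section 5).

We say that a K\"ahler manifold has \emph{bounded geometry} if each point is the center of a holomorphic coordinate ball of radius one
in which the metric is uniformly equivalent to the Euclidean metric, with uniform bounds on the derivatives of each order.
Let $C^\infty_b$ denote the space of bounded smooth functions all of whose derivatives are bounded.

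\begin{proposition}
\label{approximate}
There is a complete $G$-invariant K\"ahler metric $\omega_0$ on $X$ with bounded geometry and polynomial volume growth, so that
the function $f$ defined by $dV=e^f\omega_0^m$ belongs to $C^\infty_b\cap L^p$ for $p=m-1/2$.
\end{proposition}

\proof
We first define the metric near infinity. The function $\Psi$ is even in $z'$, so on the set $w\neq0$ its Taylor expansion takes the form
$\Psi=A+s+R$, where
$$
A=\Psi(w,0)+\Real\sum_{j,k=1}^2 q_{jk}(w)z_jz_k,\qquad s=\sum_{j,k=1}^2h_{jk}(w)z_j\bar z_k,
$$
and $R$ vanishes to order four along $z'=0$. All three summands are $\tilde G$-invariant of degree two.
Let $L$ be the compact set defined by $z'=0$ and $r=1$ inside $C$. Along $L$, the vectors $\partial/\partial z_1$ and $\partial/\partial z_2$ are tangent to $C$.
Therefore the Hermitian matrix $(h_{jk})$ is positive definite on some $\tilde G$-invariant compact neighborhood $Q$ of $L$ inside $\{r=1\}$.
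Choose $\epsilon>0$ small enough so that $s>3\epsilon$ on $C\cap\partial Q$.
For large $r_0$, the \emph{tube}
$$
W=\{u\in Y\mid r(u)\geq r_0,\quad \delta_{r(u)}^{-1}(u)\in Q,\quad s(u)\leq2\epsilon r(u)^2\}
$$
is disjoint from the cone over $\partial Q$.

Recall that the \emph{Eguchi--Hanson metric} on $B$ is $\ddb F(|z'|^2)$, where
$$
F(s)=\sqrt{1+s^2}+\log s-\log(1+\sqrt{1+s^2}).
$$
It has the same volume form as $\ddb|z'|^2$, and the $j$-th derivative of $F(s)-s$ is $O(s^{-1-j})$ for $s\ra\infty$.
Choose a smooth function $\chi$ on the real line with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. On the set $r\geq r_0$, define
$$
\Phi=\Psi+\chi\left(\frac{s}{\epsilon r^2}\right)(F(s)-s)-\chi(s)R
$$
inside the tube and $\Phi=\Psi$ outside, and set $\omega_0=\ddb\Phi$.
Where $s\leq1$ we have $\Phi=A+F(s)$. The function $A$ is smooth on $X$, because the $z_jz_k$ are holomorphic on $B$.
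Furthermore, $s$ is the product of $|\upsilon|$ with a smooth positive function, where $\upsilon$ is a local equation for the exceptional divisor.
So $\Phi-\log|\upsilon|$ is smooth, and $\omega_0$ extends smoothly over this divisor.

Next, we estimate $\omega_0$ on the tube. The set $L$ is covered by finitely many charts of $\CC^{m+1}$ with coordinates $(v,z',P)$, where $v$
consists of $m-2$ of the coordinates $w$. In such a chart, $w$ is a holomorphic function of $v$ and $P-z_1^\ell-z_2^\ell$.
We may assume that $Q$ is covered by these charts.
Near a point of the tube with $r=t$, apply $\delta_t^{-1}$ and use
$$
U=tv\quadand Z=tz'
$$
as coordinates on $Y$. Each of $\Psi,A,s,R$ then becomes $t^2$ times a function of $(U/t,Z/t)$ that is even in $Z$,
and whose derivatives are bounded independently of $t$. The coefficient of $\Omega$ is likewise an even function of $(U/t,Z/t)$.
Set $\rho=(1+|Z|^2)^{1/2}$, so that $\rho=O(t)$. We write $(1,1)$-forms as block matrices with respect to $(U,Z)$.
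Let $k$ and $h$ be the diagonal blocks of $\omega_1$ at the point $(U,0)$. These are uniformly positive definite, and $h=(h_{jk})$. By parity,
\begin{equation}
\label{blocks one}
\omega_1=\begin{pmatrix} k+O(\rho^2t^{-2}) & O(\rho t^{-1})\\ O(\rho t^{-1}) & h+O(\rho^2t^{-2})\end{pmatrix}.
\end{equation}
Let $h'$ be the Eguchi--Hanson metric in the variable $Z$ that is formed with the constant Hermitian matrix $h$.
On the set $s\geq1/2$ we have $\det(h')=\det(h)$ and $h'-h=O(\rho^{-4})$.
On this set, the two terms in $\Phi-\Psi$ are $O(\rho^{-2})$ and $O(t^{-2})$, respectively, and the second is supported where $\rho$ is bounded.
Each derivative with respect to $U$ contributes a factor $t^{-1}$, and each derivative with respect to $Z$ a factor $\rho^{-1}$.
Moreover, $s$ differs from the Hermitian form $h$ by $O(\rho^4t^{-2})$, and the first cut-off function differs from $1$ only where $\rho$ is comparable to $t$.
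Thus
\begin{equation}
\label{blocks two}
\omega_0-\omega_1=\begin{pmatrix} O(\rho^{-2}t^{-2}) & O(\rho^{-3}t^{-1})\\ O(\rho^{-3}t^{-1}) & h'-h+O(\rho^{-2}t^{-2})\end{pmatrix}.
\end{equation}
The determinant of a block matrix is the product of the determinants of its diagonal blocks, plus a sum of monomials having
at least two factors from the off-diagonal blocks. In passing from $\omega_1$ to $\omega_0$, the product changes by
$$
\det(k)(\det(h')-\det(h))+O(\rho^2t^{-2}\cdot\rho^{-4})+O(\rho^{-2}t^{-2}),
$$
and the sum changes by $O(\rho t^{-1}\cdot\rho^{-3}t^{-1})+O(\rho^2t^{-2}\cdot\rho^{-4})$. Together with (\ref{error cone}), this gives
\begin{equation}
\label{error tube}
\omega_0^m=(1+O(\rho^{-2}t^{-2}))\,dV.
\end{equation}
On the set $s\leq 1$, we regard $Z$ as a point in a fixed compact subset of $B$, and use coordinates on $B$.
Here $A$ is $t^2$ times a smooth function of $U/t$ and the $Z_jZ_k/t^2$. So the diagonal blocks of
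$\omega_0=\ddb(A+F(s))$ are $k+O(t^{-2})$ and $h'+O(t^{-2})$, and the off-diagonal blocks are $O(t^{-1})$.
By (\ref{error cone}) and (\ref{blocks one}), the form $dV$ agrees with the volume form of $k\oplus h$, and hence with that of $k\oplus h'$, up to a factor $1+O(t^{-2})$.
Thus (\ref{error tube}) holds here as well.

These estimates also show that $\omega_0$ is positive if $r_0$ is large. Indeed, it is close to $\omega_1$ where $\rho$ is large,
and converges to the product metric $k\oplus h'$ for $t\ra\infty$ where $\rho$ is bounded. The same applies to all derivatives.
So the metric has bounded geometry at infinity, and $f$ is bounded together with its derivatives.
The region $t\leq r\leq2t$ has volume $O(t^{2m})$, and its boundary components have distance comparable to $t$.
By (\ref{error cone}) and (\ref{error tube}), the integral of $|f|^p$ over this region is bounded by a multiple of
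$$
t^{2m-\kappa p}+t^{2m-4-2p}\int_1^\infty\rho^{3-2p}\,d\rho=O(t^{-3}),
$$
where we use $p\geq5/2$ and $\kappa>4$. Summing over $t=2^jr_0$, we infer that $|f|^p$ is integrable at infinity.

It remains to extend $\omega_0$ over the compact part of $X$. The $G$-invariant function
$$
\Phi'=\log(1+|w|^2)+\log|z'|^2+\log(1+|z'|^4)
$$
is a potential for a K\"ahler form on $\CC^{m-1}\times B\subset\CC^{m-1}\times\PP^1\times\CC^3$, with the same logarithmic pole as $\Phi$.
The difference $\Phi-\Phi'$ is smooth and equals $r^2+O(\log r)$. For a large constant $b$, the regularized maximum of $\Phi-b$ and $\Phi'$
therefore coincides with $\Phi'$ near $r=r_0$, and with $\Phi-b$ near infinity. Extending it by $\Phi'$, we obtain a potential for the desired metric.
\qed

\begin{lemma}
\label{sobolev}
Set $\nu=m/(m-1)$. There is a constant $C_0$ so that the Sobolev inequality $\|u\|_{2\nu}\leq C_0\|\nabla u\|_2$ holds
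for all compactly supported smooth functions on $(X,\omega_0)$.
\end{lemma}

\proof
Extend $\omega_1$ to an $\iota$-invariant Riemannian metric on $Y$. Being asymptotically conical, it satisfies this inequality (see \cite{Hein}),
and so does $Y/\iota$. We transfer the inequality to $X$ by the usual discretization argument.
Outside a compact set, the map $\pi:X\ra Y/\iota$ is bi-Lipschitz away from $s\leq1$, and near $s\leq1$ it is uniformly modelled on
the product of $\CC^{m-2}$ with $B\ra\CC^2/\{\pm1\}$. So images and preimages of sets of bounded diameter have uniformly bounded diameter.

Choose a maximal $1$-separated set $\{y_j\}$ in $Y/\iota$, and a partition of unity $\{\phi_j\}$ with uniformly bounded gradients, so that $\phi_j$
equals $1$ on the ball of radius $1/4$ about $y_j$ and is supported in the ball of radius $2$.
Choose balls $B_j\subset X$ of a fixed radius containing the preimages of the supports. The concentric balls of any fixed radius have bounded overlap.
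Let $u_j$ be the mean value of $u$ on $B_j$, and set $u'=\sum u_j\phi_j$.
By bounded geometry, the Poincar\'e and Sobolev inequalities hold uniformly on balls of fixed radius in $X$.
The former gives $\|\nabla u'\|_2\leq C_1\|\nabla u\|_2$. Since $2\nu\geq2$, the latter gives
$$
\|u\|_{2\nu}\leq C_2\Bigl(\sum|u_j|^{2\nu}\Bigr)^{1/2\nu}+C_2\|\nabla u\|_2\leq C_3\|u'\|_{2\nu}+C_2\|\nabla u\|_2.
$$
The assertion now follows from the inequality for $u'$.
\qed

\section{The Monge--Amp\`ere equation}
\label{Monge}

The function $f$ is only known to decay like $r^{-2}$ along the exceptional divisor. So we need a version of the existence theorem of
Tian and Yau \cite{Tian; Yau} that assumes integrability rather than pointwise decay. We include the argument, which follows theirs.

\begin{proposition}
\label{solution}
There is a $G$-invariant function $u\in C_b^\infty$ on $X$ so that $\omega=\omega_0+\ddb u$ is a K\"ahler metric uniformly equivalent to $\omega_0$,
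with $\omega^m=e^f\omega_0^m$.
\end{proposition}

\proof
According to Cheng and Yau (\cite{Cheng; Yau}, Section 4), bounded geometry ensures that for each $0<\tau\leq1$ the equation
$$
(\omega_0+\ddb u)^m=e^{f+\tau u}\omega_0^m
$$
has a unique solution $u=u_\tau\in C_b^\infty$ for which $\omega_\tau=\omega_0+\ddb u$ is uniformly equivalent to $\omega_0$.
By uniqueness, it is $G$-invariant. We claim that $\sup|u_\tau|$ is bounded independently of $\tau$.

Set $\Theta=\sum_{j=0}^{m-1}\omega_0^j\wedge\omega_\tau^{m-1-j}\geq\omega_0^{m-1}$, so that
$$
\ddb u\wedge\Theta=\bigl(e^f(e^{\tau u}-1)+(e^f-1)\bigr)\,\omega_0^m.
$$
Choose a smooth function $\varrho\geq0$ with bounded gradient and bounded difference from a distance function,
and write $\psi=e^{-\varepsilon\varrho}$ for $\varepsilon>0$. This function is integrable, because the volume growth is polynomial.
Let $a\geq p$. Multiplying the equation by $\psi u|u|^{a-2}$ and integrating by parts, we get
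\begin{multline*}
(a-1)\int\psi|u|^{a-2}\,i\partial u\wedge\bar\partial u\wedge\Theta+\int\psi e^f(e^{\tau u}-1)u|u|^{a-2}\,\omega_0^m\\
=\int\psi(1-e^f)u|u|^{a-2}\,\omega_0^m-\int u|u|^{a-2}\,i\partial\psi\wedge\bar\partial u\wedge\Theta.
\end{multline*}
The second term is at least $c_\tau\int\psi|u|^a$ for some $c_\tau>0$. By the Cauchy--Schwarz inequality, the last term is bounded by
half of the first term plus $C_\tau\varepsilon^2\int\psi|u|^a$. For small $\varepsilon$ it can thus be absorbed on the left.
Since $f\in L^a$, H\"older's inequality then bounds $\int\psi|u|^a$ independently of $\varepsilon$, whence $u\in L^a$.
Letting $\varepsilon\ra0$ and applying Lemma \ref{sobolev} to $|u|^{a/2}$, we obtain
\begin{equation}
\label{iteration}
\|u\|_{a\nu}^a\leq C_4\,a\int|f|\,|u|^{a-1},
\end{equation}
where the constant depends neither on $a$ nor on $\tau$.

Set $b=ma/(a+m-1)$, so that $1/b+(a-1)/(a\nu)=1$. Since $p<m$, we can fix some $a=a_0$ with $b\geq p$.
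Then (\ref{iteration}) and H\"older's inequality yield $\|u\|_{a_0\nu}\leq C_4a_0\|f\|_b$.
Furthermore, the norms $\|f\|_a$ with $a\geq p$ are uniformly bounded. So (\ref{iteration}) shows that the numbers $M_a=\max(1,\|u\|_a)$ satisfy
$M_{a\nu}\leq(C_5a)^{1/a}M_a$. Iterating this for $a=a_0\nu^j$ with $j\geq1$ proves the claim.

Yau's second order estimate \cite{Yau}, applied with the generalized maximum principle as in \cite{Cheng; Yau},
now shows that the $\omega_\tau$ are equivalent to $\omega_0$ with constants independent of $\tau$.
The interior estimates for the Monge--Amp\`ere equation then bound all derivatives of $u_\tau$ uniformly.
Along some sequence $\tau\ra0$, the $u_\tau$ converge in $C^\infty$ on compact sets, and the limit has the desired properties.
\qed

\begin{theorem}
\label{case su}
For each $m\geq3$ and each finite subgroup $\Gamma\subset\Or(2)$, there is a complete Riemannian $2m$-manifold whose holonomy group
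has identity component $\SU(m)$ and group of components $\Gamma$.
\end{theorem}

\proof
Up to conjugacy, $\Gamma$ is generated by a rotation of some order $d\geq1$, possibly together with a reflection.
Form the manifold $X$ for this $d$. The metric of Proposition \ref{solution} is complete and $G$-invariant, and has volume form $dV$.
By Proposition \ref{holonomy su}, its holonomy group is $\SU(m)$.
In light of Proposition \ref{free dihedral} and Lemma \ref{quotient}, we may take $X/\langle g\rangle$ or $X/G$, respectively.
\qed

\section{Exceptional holonomy and the classification}
\label{Exceptional}

The only disconnected group that remains is $G_2\times\{\pm1\}$. Here we need a complete $G_2$-manifold
with a free isometric involution that changes the sign of the 3-form.

Let $\Un(1)\subset\SU(2)$ be the diagonal subgroup, and embed it into $\SU(2)\times\SU(2)$ via $z\mapsto(z,z^{-1})$.
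Let it act on $\CC$ with weight four, and consider the 7-manifold
$$
M=(\SU(2)\times\SU(2))\times_{\Un(1)}\CC.
$$
This is the space $M_{1,1}$ of Foscolo, Haskins and Nordstr\"om. They show in \cite{Foscolo; Haskins; Nordstroem}, Section 7,
that it carries a complete asymptotically conical torsion-free $G_2$-structure, which outside the zero section takes the form
$$
\varphi=\theta_1'\wedge\theta_2'\wedge\theta_3'-\theta_1\wedge\theta_2\wedge\theta_3
+d\bigl(a\,(\theta_1\wedge\theta_1'+\theta_2\wedge\theta_2')+b\,\theta_3\wedge\theta_3'\bigr).
$$
Here the points are written as $[g_1,g_2,v]$ with real $v>0$, the $\theta_j$ and $\theta_j'$ are the standard left-invariant coframes
on the two copies of $\SU(2)$, and $a,b$ are functions of $v$.

\begin{proposition}
\label{case g2}
The manifold $M$ has holonomy group $G_2$. The map
$$
\sigma:M\longrightarrow M,\quad [g_1,g_2,v]\longmapsto[g_2,-g_1,\bar v]
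$$
is a free isometric involution, and $M/\sigma$ has holonomy group $G_2\times\{\pm1\}$.
\end{proposition}

\proof
Clearly $M$ is simply connected. If its holonomy group were smaller than $G_2$, then $M$ would split off a line.
Since the curvature tends to zero at infinity, $M$ would then be flat, hence contractible. But it retracts onto a closed 5-manifold.

The map $\sigma$ is well-defined, because interchanging the factors induces inversion on the embedded circle.
Its square is multiplication by $(-1,-1)$, which lies in this circle and acts trivially on $\CC$. So $\sigma$ is an involution.
A fixed point would give some $z\in\Un(1)$ with $g_2=g_1z$ and $-g_1=g_2z^{-1}=g_1$, which is impossible.
Finally, $\sigma^*$ interchanges $\theta_j$ and $\theta_j'$, whence $\sigma^*\varphi=-\varphi$.
The forms $\varphi$ and $-\varphi$ determine the same metric, and we conclude with Lemma \ref{quotient}.
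\qed

\medskip
Combining the results of all sections, we obtain:

\begin{theorem}
\label{main}
Let $n\geq5$. A compact subgroup $H\subset\Or(n)$ is the holonomy group of a complete connected Riemannian $n$-manifold that is
locally irreducible and not locally symmetric only if $H^0$ is conjugate to a Berger group.
Conversely, every compact subgroup $H\subset\Or(n)$ whose identity component is a Berger group
is the holonomy group of a complete connected Riemannian $n$-manifold.
\end{theorem}

\proof
The first assertion is Berger's theorem. For the converse, we go through the normalizers listed in Section \ref{Holonomy}.
The cases $H^0=\SO(n)$ and $\Un(m)$ are covered by Proposition \ref{easy}, the case $\Spq(m)$ by Theorem \ref{case sp},
the case $\SU(m)$ by Theorem \ref{case su}, and the case $G_2$ by Proposition \ref{case g2}.
In the two remaining cases $H$ is connected. The group $\Spq(m)\cdot\Spq(1)$ is realized by quaternionic projective space,
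and $\Spin(7)$ by the metric of Bryant and Salamon \cite{Bryant; Salamon}.
\qed

\medskip
Two problems are left open by our constructions:

\begin{question}
Which finite subgroups $\Gamma\subset\SO(3)$ occur for complete 4-manifolds with $H^0=\Spq(1)$?
The cyclic groups and the four-group do occur (\cite{Suvaina}, \cite{Wright}, \cite{Hitchin}), and we know of no others.
\end{question}

\begin{question}
Is there a complete manifold with $H^0=\SU(m)$ or $\Spq(m)$ whose holonomy group has infinitely many components?
Such a manifold would have infinite fundamental group, and could not be compact.
\end{question}

\end{document}
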